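\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Translations, tubes, and local uniformization in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\textbf{Summary}}
\medskip\noindent
Let $\nu$ be a valuation with rational values and residue field $k$ on a function field of dimension four over an algebraically closed field $k$ of characteristic $p>0$. A generic translation of one coordinate turns $\nu$ into a valuation whose centre is a curve, to which resolution in dimension three applies. A translation by a general constant then carries the result back to $\nu$. I use this to prove the following.

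\noindent 1) If $\nu$ dominates one regular local ring, every ideal can be made monomial along $\nu$.

\noindent 2) If one coordinate is a limit of algebraic functions of the others, $\nu$ can be uniformized.

\noindent 3) A covering $z^p=b(x_1,x_2,x_3,y)$ can be uniformized when the approximations of $y$ by algebraic functions of the $x_i$ have large enough local degree.

\noindent 4) The uniformization of all these valuations reduces to one remaining case, which I describe and do not solve.

\tableofcontents

\section{\textbf{Introduction}}

In characteristic $p$, local uniformization is known in dimension at most three \cite{CP1,CP2}, for Abhyankar valuations \cite{KK1,T2}, and after a purely inseparable extension of the function field \cite{Te}. In \cite{T1} Teissier proposed to attack the general case through the graded algebra of the valuation. He observed that the endless sequence of equations attached to a semigroup which is not finitely generated can push singularities away to infinity, and called this the \emph{abyssal phenomenon}. See \cite{T3,PP} for the present state of that program. General resolution theorems have been announced, for instance in \cite{Hu}; I do not use them.

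In dimension four, the valuations farthest from being Abhyankar are those with residue field $k$ and values in $\mathbf Q$. They are the main subject of this text. \emph{I do not prove local uniformization for all of them.} I prove the embedded form of the statement, and the non-embedded form in two situations, in the second of which the abyssal phenomenon does the work.

Throughout, $k$ is algebraically closed of characteristic $p>0$, $K$ is a function field of dimension $d$ over $k$, and valuations are trivial on $k$. As in \cite{T1}, a valuation is \emph{rational} if its residue field is $k$. A \emph{model} of $\nu$ is a local $k$-algebra essentially of finite type, with fraction field $K$, dominated by the valuation ring $O$. I say that $\nu$ is \emph{uniformizable} if, for every finite set $S\subset K^*$, there is a regular model containing $S\cap O$ in which every element of $S$ is a unit times a Laurent monomial in one regular system of parameters. Monomialization is therefore part of the definition.

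\begin{theorem}\label{A}
Let $d=4$ and let $\nu$ be rational, of rational rank one. If $\nu$ has a regular model, or more generally a model of multiplicity less than $p$, then $\nu$ is uniformizable. In particular, every nonzero ideal on a smooth fourfold becomes principal and monomial along each such valuation centred on it.
\end{theorem}

A valuation of height one extends to an absolute value on the algebraic closure $\overline K$. I call it \emph{degenerate} if $K$ lies in the closure of $\overline L$ for some subfield $L\supset k$ of dimension less than $d$. The henselization of $K$ is written $K^h$.

\begin{theorem}\label{B}
Let $\nu$ be rational, of height one.

\noindent a) Suppose that $K$, of any dimension, is separable over a subfield $L$ of dimension at most three and lies in the closure of $\overline L$. Then $K^h$ is the henselization of a purely transcendental extension of $k$.

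\noindent b) If $d=4$ and $\nu$ is degenerate, then $\nu$ is uniformizable.
\end{theorem}

Let $y$ be transcendental over a subfield $L$. Its \emph{radius} is $r=\inf_{a\in\overline L}|y-a|$. For $\rho>r$ put $D_\rho=\{a\in\overline L: |y-a|\le\rho\}$. The \emph{local degree} $q(\rho)$ is the least number of zeros in $D_\rho$, counted with multiplicity, of a nonzero polynomial of $L[Y]$ which has at least one zero there.

\begin{theorem}\label{C}
Let $L=k(x_1,x_2,x_3)$, let $\nu$ be a rational valuation of rational rank one of $L(y)$, and let $b\in L[y]$ not be a $p$-th power. Suppose that $q(\rho)>\deg_yb$ for all $\rho$ in some non-empty open interval. Then the extension of $\nu$ to $L(y)(b^{1/p})$ is uniformizable.
\end{theorem}

Thus, if $q(\rho)\to\infty$ as $\rho\to r$, the conclusion holds for every $b$. This covers a natural class of valuations with infinite wild ramification (Example \ref{ex}). The last section shows that the coverings $z^p=b$ contain the whole difficulty for these valuations, and says what a counterexample would have to satisfy.

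Theorem \ref{B} extends the result of Knaf and Kuhlmann \cite{KK2} on fields lying in the completion of an Abhyankar subfield. The passage from monomialization to uniformization in the absence of defect goes back to Zariski and is studied in \cite{CM}. Henselian rationality in relative dimension one is treated in \cite{Ku,Te}, and recently in \cite{DL,DG}. The idea of replacing a non-Abhyankar point by the discs around it, so as to lower the transcendence defect, is taken from \cite{Te}. The valuations attached to these discs and their expansions in key polynomials are those of MacLane \cite{ML}. The descent in Section \ref{hens} is close in spirit to that of \cite{CP1}. What I believe to be new is the return from the disc to the given valuation by a constant translation, and the auxiliary tube of Section \ref{insep}.

The proofs are inductive steps, valid in any dimension, and I write them as such. Valuations of height one and rational rank two or three on a fourfold are treated only when they are degenerate.

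\section{\textbf{Sorites on models and radii}}

\subsection{The input from lower dimension}
Consider the following statement.

\medskip\noindent
$(U_e)$: \emph{every valuation of a function field of dimension $n$ over $k$, whose residue field has transcendence degree at least $n-e$, is uniformizable.}

\medskip\noindent
The statement $(U_3)$ is true. Indeed such a valuation has a model of dimension at most three. Reduced separated quasi-excellent schemes of dimension at most three have a resolution of singularities \cite[Theorem 1.1]{CP2}. On a regular excellent scheme of that dimension, ideals can be principalized \cite[Proposition 4.4]{CP1} and divisors can be given normal crossings \cite{CJS}.

\begin{lemma}\label{open}
Let $R'$ be a regular model of a valuation $\nu'$ of height one, and let $S$ be a finite set of elements which are monomials times units in $R'$. One can write $R'=B_{\mathfrak p}$, with $B$ of finite type and $B$, $B/\mathfrak p$ smooth, so that the following holds. There is a finite set $T\subset K^*$ such that every rational valuation $\mu$ taking the same values as $\nu'$ on $T$ has a regular model $B_{\mathfrak n}$ with $\mathfrak n\supset\mathfrak p$, in which the elements of $S$ are monomials times units.
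\end{lemma}

\begin{proof}
Write $R'=B_{\mathfrak p}$ and invert an element outside $\mathfrak p$. We may then assume that $B$ and $B/\mathfrak p$ are smooth, that $\mathfrak p$ is generated by the given parameters of $R'$, and that the units involved are units of $B$. Take for $T$ these parameters and a set of nonzero generators of $B$. The centre $\mathfrak n$ of $\mu$ contains $\mathfrak p$, and the parameters are part of a regular system of parameters at $\mathfrak n$.
\end{proof}

\subsection{Radii}
From now on valuations have height one and are written multiplicatively. Recall that $K$ is dense in $K^h$, and that the closure of an algebraically closed subfield of $\overline K$ is algebraically closed.

Let $\partial^{(j)}$ be the Hasse derivatives with respect to $y$. If $f\in L[y]$ has zeros $a_1,\dots,a_n$, then
\begin{equation}\label{newton}
\sum_j\partial^{(j)}f\cdot c^j=f(y+c)=f(y)\prod_i\Bigl(1+\frac{c}{y-a_i}\Bigr).
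\end{equation}
Hence $\max_j|\partial^{(j)}f|\rho^j=|f|\prod_i\max(1,\rho/|y-a_i|)$. The largest index giving the maximum is the number of $a_i$ with $|y-a_i|\le\rho$, and the smallest is the number with $|y-a_i|<\rho$.

\begin{lemma}\label{radii}
Let $\nu$ be rational and $d\ge3$. Let $x_1,\dots,x_d$ be a transcendence basis, $L_i$ the field generated by the $x_l$ with $l\neq i$, and $r_i$ the radius of $x_i$ over $L_i$.

\noindent a) The valuation is degenerate if and only if some $r_i$ is zero.

\noindent b) If it is not degenerate, then $|\partial f/\partial x_i|\le|f|/r_i$ on $k(x)$, and each group $|L_i^*|$ is dense in $\mathbf R_{>0}$.

\noindent c) If $r_i=0$, or if $\nu$ has rational rank one, the infimum defining $r_i$ is not attained.
\end{lemma}

\begin{proof}
If $r_i=0$, then $K$ lies in the closure of $\overline{L_i}$. Suppose that all $r_i$ are positive. By \eqref{newton}, every polynomial $f$ satisfies $|\partial^{(\alpha)}f|\le|f|\prod r_i^{-\alpha_i}$. So $|f(x')|=|f(x)|$ whenever $|x'_i-x_i|<r_i$ for all $i$. Such a point $x'$ has algebraically independent coordinates, so $\nu$ is not degenerate. This proves a) and the inequality in b).

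Suppose that $|L_d^*|$ is discrete. The completion of $L_d$ is then finite over that of $k(x_1)$. By continuity of roots $x_2$ is a limit of elements algebraic over $k(x_1)$, and $r_2=0$. The other $L_i$ are treated alike, and b) follows.

If $r_i=0$, then c) is clear. In rational rank one, for $a\in\overline{L_i}$ there is $a'\in\overline{L_i}$ with $|a'|=|x_i-a|$. Since the residue field is $k$, there is $\gamma\in k$ with $|x_i-a-\gamma a'|<|x_i-a|$.
\end{proof}

\section{\textbf{Translating a valuation}}\label{transl}

Let $\nu$ be a rational valuation of $L(y)$, non-trivial on $L$, and let $\pi\in L^*$. For $f\in L(y)$ put $f_j=\pi^j\partial^{(j)}f$. Let $\tau_c$ be the translation $y\mapsto y+\pi c$, so that $\tau_cf=\sum f_jc^j$ for a polynomial $f$.

The \emph{tube valuation} $\nu_\pi$ is the pull-back by $\tau_c$ of the Gauss valuation of $L(y)(c)$. On polynomials it is given by
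$$|f|_\pi=\max_j|f_j|.$$
For $\gamma\in k$, the map $\tau_\gamma$ is an automorphism of $L(y)$, and I put $\nu_\gamma=\nu\circ\tau_\gamma$.

\begin{lemma}\label{tube}
a) We have $|f_j|_\pi\le|f|_\pi$ for all $f\in L(y)$ and all $j$.

\noindent b) On a given finite set, $\nu_\gamma$ and $\nu_\pi$ agree for all but finitely many $\gamma\in k$.

\noindent c) If the radius $r$ is not attained and $|\pi|>r$, the residue field of $\nu_\pi$ is transcendental over $k$.
\end{lemma}

\begin{proof}
For polynomials, a) follows from
\begin{equation}\label{binom}
(f_j)_i=\binom{i+j}{j}f_{i+j}.
\end{equation}
It extends to quotients by Leibniz's rule and the recursion
\begin{equation}\label{inverse}
f\cdot(1/f)_j=-\sum_{l=1}^{j}f_l\,(1/f)_{j-l}\qquad(j\ge1).
\end{equation}

For b), divide $\sum f_jc^j$ by a coefficient of largest absolute value. Its reduction is a nonzero polynomial over $k$, and it suffices that $\gamma$ is not a root.

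For c), take $P\in L[Y]$ with a zero in $D_{|\pi|}$. Every $|y-a|$ with $a\in\overline L$ lies in $|\overline L^*|$, since it equals $|a'-a|$ for any $a'$ closer to $y$. So $|P^n|_\pi=|a|$ for some $n\ge1$ and $a\in L$. By \eqref{newton}, the reduction of $\tau_c(P^n/a)$ is a non-constant polynomial in $c$.
\end{proof}

\begin{proposition}\label{rational}
Let $d\ge3$ and assume $(U_{d-1})$. A rational valuation $\nu$ of $k(x_1,\dots,x_d)$ which is degenerate or of rational rank one is uniformizable.
\end{proposition}

\begin{proof}
In the degenerate case let $y$ be a coordinate of radius zero, and otherwise any coordinate. Let $L$ be generated by the other coordinates. Let $S$ be a finite set of nonzero rational functions, and $S_0$ the set of their numerators and denominators.

By Lemma \ref{radii} there is $\pi\in L^*$ with $|\pi|>r$ such that no $f\in S_0$ has a zero in $D_{|\pi|}$. By \eqref{newton} and \eqref{binom},
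$$|f|_\pi=|f|,\qquad |f_j/f|_\pi<1\qquad(f\in S_0,\ j\ge1).$$
By Lemma \ref{tube} c) and $(U_{d-1})$, the valuation $\nu_\pi$ is uniformizable. Uniformize it for the set formed by $S$, $S_0$ and the nonzero $f_j/f$.

By Lemmas \ref{open} and \ref{tube} b), for a general $\gamma\in k$ we obtain a regular model $R$ of $\nu_\gamma$. It contains $S\cap O$, the elements of $S_0$ are monomials times units in it, and the $f_j/f$ lie in its maximal ideal. Therefore
$$\tau_{-\gamma}f=f\cdot\Bigl(1+\sum_{j\ge1}(-\gamma)^jf_j/f\Bigr)$$
is $f$ times a unit of $R$, for every $f\in S_0$. The ring $\tau_\gamma(R)$ is a regular model of $\nu$ with the required properties.
\end{proof}

\section{\textbf{Going to the henselization and back}}\label{hens}

I first record an estimate. Let $R$ be a regular model of a rational valuation of a field $F$, with maximal ideal $\mathfrak m$ and parameters $u_1,\dots,u_d$. Put $\eta=\max|u_i|<1$. Let $\varphi\colon F\to\overline F$ be a $k$-embedding which preserves the absolute value, and put $\delta=\max|\varphi u_i-u_i|$.

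Each $g\in R$ is the sum of its Taylor series in $u$, and $\varphi g$ is the sum of the same series in $\varphi u$. Hence
\begin{equation}\label{lip}
|\varphi g-g|\le\delta\quad(g\in R),\qquad|\varphi g-g|\le\delta\eta^{N-1}\quad(g\in\mathfrak m^N).
\end{equation}
In particular $\varphi$ is the identity if $\delta=0$.

\begin{proposition}\label{equiv}
Let $d\ge3$ and assume $(U_{d-1})$. Let $\nu$ be a rational valuation of $K$ which is degenerate or of rational rank one. The following conditions are equivalent:

\noindent i) $\nu$ has a regular model;

\noindent ii) $K^h=k(v)^h$ for some $v=(v_1,\dots,v_d)$ in $K^h$;

\noindent iii) $\nu$ is uniformizable.
\end{proposition}

\begin{proof}
Clearly iii) implies i). A regular model with parameters $v$ is essentially \'etale over $k[v]$ with trivial residue extension, so i) implies ii). Assume ii). The hypothesis on $\nu$ depends only on the valued field $\overline K$, so it holds for all the fields used below.

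\emph{Ascent.} Let $F_0$ be uniformizable, with valuation ring $O_0$, and let $F\subset F_0^h$ be finite over $F_0$. I claim that $F$ is uniformizable. Its valuation ring is a localization of $O_0[z]$, where $z$ is a root of a monic polynomial $P\in O_0[Z]$ and $P'(z)$ is a unit. Up to a unit of that localization, each of its nonzero elements is an element $g$ of $O_0[z]$, and $g$ divides in $O_0[z]$ a nonzero element $a$ of $O_0$.

Given finitely many such elements, take a regular model $R_0$ of $F_0$ which contains all the coefficients involved and in which the elements $a$ are monomials times units. The localization of $R_0[z]$ at the centre is essentially \'etale over $R_0$, so it is regular with the same parameters. Each $g$ divides a monomial in it, and is therefore a monomial times a unit. This proves the claim.

\emph{Descent.} By Proposition \ref{rational} and the ascent, $F=K(v)$ is uniformizable. Since $F\subset K^h$, there are models $A$ of $K$ and $A'$ of $F$ with $A'$ essentially \'etale over $A$. They have the same completion. Take a regular model $R\supset A'$ of $F$, with parameters $u_i=a_i/a_0$, where $a_0,\dots,a_d\in A'$.

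Choose $a'_i\in A$ congruent to $a_i$ modulo $\mathfrak m_{A'}^N$, and put $u'_i=a'_i/a'_0\in K$. For large $N$ we have $|a_0'|=|a_0|$ and
$$\epsilon_i:=u'_i-u_i=\frac{n_i}{a_0a'_0},\qquad n_i\in\mathfrak m^N.$$
Take $N$ so large that also $\theta:=\eta^{N-1}/|a_0|^4<1$. Then $|\partial\epsilon_i/\partial u_l|\le\theta$, so $u'$ is a separating transcendence basis of $F$.

Let $\varphi$ be an embedding of $F\cdot k(u')^h$ in $\overline K$ over $k(u')^h$. It preserves the absolute value. By \eqref{lip},
$$\delta=\max|\varphi u_i-u_i|=\max|\varphi\epsilon_i-\epsilon_i|\le\theta\delta .$$
So $\delta=0$ and $\varphi$ is the identity. Hence $k(u')\subset K\subset k(u')^h$. Proposition \ref{rational} and the ascent now show that $K$ is uniformizable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The case of a regular model is Proposition \ref{equiv}, since $(U_3)$ holds.

Let $R$ be a model of multiplicity $e(R)<p$, and let $x$ be a system of parameters generating a reduction of its maximal ideal. Then $R^h$ is finite of generic rank $e(R)$ over the henselization of $k[x]$ at the origin. So $e=[K^h:k(x)^h]$ is at most $e(R)$ and is prime to $p$.

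By Ostrowski's lemma this extension is totally and tamely ramified. Its value groups lie in $\mathbf Q$, so it is generated by an $e$-th root of a single element $f\in k(x)$. By Proposition \ref{rational} we may write $f$ as a unit times $u^\alpha$ in a regular model of $k(x)$ with parameters $u$. The unit has an $e$-th root in the henselization. So $K^h$ is the henselization of $k(u,u^{\alpha/e})$. This is the fraction field of the algebra of the lattice $\mathbf Z^4+\mathbf Z\alpha/e$, hence is purely transcendental. Proposition \ref{equiv} applies.

For the last assertion, let $S$ consist of the generators of the local ring, the generators of the ideal and their ratios.
\end{proof}

\section{\textbf{Degenerate valuations}}

Here the field has no global translations. They are replaced by very small ones, which exist in the henselization.

\begin{proposition}\label{degen}
Assume $(U_e)$. Let $\nu$ be rational, and let $K$ be separable over a subfield $L$ of dimension at most $e$ and contained in the closure of $\overline L$. Then $K^h$ is the henselization of a purely transcendental extension of $k$.
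\end{proposition}

\begin{proof}
Let $y=(y_1,\dots,y_n)$ be a separating basis of $K$ over $L$. Write $K=L(y)(z)$, where $F(y,z)=0$ for an irreducible $F\in L[Y,Z]$ with $F_Z(y,z)\neq0$. Let $\widehat K\langle c\rangle$ be the Tate algebra in $c=(c_1,\dots,c_n)$ over the completion of $K$.

If $\pi\in L^*$ is small enough, Hensel's lemma gives $z(c)\in\widehat K\langle c\rangle$ with
$$F(y+\pi c,z(c))=0,\qquad z(0)=z,$$
and the norm of $z(c)-z$ tends to zero with $\pi$. This defines an injective homomorphism $\tau_c\colon L[y,z]\to\widehat K\langle c\rangle$. Pulling back the Gauss norm gives a valuation $\nu_\pi$ of $K$.

Choose $P_i\in L[Y]$ with a zero at distance less than $|\pi|$ from $y_i$. The argument of Lemma \ref{tube} c) gives an element of $K$ whose residue is a non-constant polynomial in $c_i$ alone. So the residue field of $\nu_\pi$ has transcendence degree at least $n$, and $\nu_\pi$ has a regular model by $(U_e)$.

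For $\gamma\in k^n$, evaluation at $c=\gamma$ gives a homomorphism $\tau_\gamma$. It is injective because $y+\pi\gamma$ is a transcendence basis over $L$. It extends to an embedding $K\to K^h$, since $z(\gamma)$ is a root produced by Hensel's lemma.

The field $\tau_\gamma(K)$ contains $L(y)$. For small $\pi$, Hensel's lemma applies to $F(y,Z)$ at the approximate root $z(\gamma)$, and the root it produces is $z$. Hence $\tau_\gamma(K)^h=K^h$.

The reduction of a nonzero element of $\widehat K\langle c\rangle$, suitably scaled, is a nonzero polynomial over $k$. So on a given finite set $\nu\circ\tau_\gamma$ agrees with $\nu_\pi$ for general $\gamma$. By Lemma \ref{open}, $\nu\circ\tau_\gamma$ has a regular model. The images under $\tau_\gamma$ of its parameters generate a field whose henselization is $K^h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Part a) is the case $e=3$. For b), take a separating transcendence basis of $K$ over $k$. By Lemma \ref{radii} a), one of its elements has radius zero over the field $L$ generated by the other three. Apply a) and Proposition \ref{equiv}.
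\end{proof}

\section{\textbf{Inseparable coverings and the abyssal phenomenon}}\label{insep}

In this section $d\ge3$ and $(U_{d-1})$ is assumed. Let $L=k(x_1,\dots,x_{d-1})$ and $K_0=L(y)$, and let $\nu$ be a rational valuation of $K_0$ of rational rank one. Let $b\in L[y]$ not be a $p$-th power, and put $\beta=b^{1/p}$ and $K=K_0(\beta)$. Valuations of $K_0$ extend uniquely to $K_0^{1/p}$, and I keep the same names for the extensions.

The degenerate case is settled by Lemma \ref{radii} a) and Propositions \ref{degen} and \ref{equiv}. So I assume that $\nu$ is not degenerate.

\subsection{A criterion}
Fix $\pi\in L^*$ with $|\pi|>r$, and for $f\in K_0$ put
$$\lambda(f)=\inf_{g\in K_0}|f-g^p|_\pi .$$
I claim that $\lambda(b)>0$. The partial derivatives commute with the $\partial^{(j)}$, so the inequalities of Lemma \ref{radii} b) hold also for $\nu_\pi$. Some partial derivative does not kill $b$, and all of them kill $g^p$. The claim follows.

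\begin{proposition}\label{crit}
If $\lambda(b_j)<\lambda(b)$ for all $j\ge1$, the valuation $\nu$ of $K$ is uniformizable.
\end{proposition}

The covering is not preserved by the translations. The idea is to place it in a tube, in one more dimension, which is thick enough to contain all the translated coverings.

\begin{proof}
Since $|L^*|$ is dense, we can choose $\mu\in L^*$ and decompositions $b_j=g_j^p+e_j$ with
$$|e_j|_\pi<|\mu|^p<\lambda(b)\qquad(1\le j\le\deg_yb).$$
Let $t$ be a new variable, and give $K(t)$ the Gauss valuation over $\nu_\pi$. Put
$$z=\beta+\mu t,\qquad E=K_0(z),\qquad s=\frac{z^p-b}{\mu^p}=t^p,$$
and let $\nu'$ be the induced valuation of $E$. The field $E$ has dimension $d+1$. By Lemma \ref{tube} c), the residue field of $\nu'$ has transcendence degree at least two. So $\nu'$ is uniformizable by $(U_{d-1})$.

\emph{The residue of $s$ is not a $p$-th power.} In this paragraph $K_0$ carries the valuation $\nu_\pi$. Let $P\in K_0[Z]$ be nonzero of degree less than $p$, and suppose that it has a root $a$ with $|\beta-a|_\pi\le|\mu|$. As $\beta$ is purely inseparable over $K_0$, all conjugates of $a$ over $K_0^h$ satisfy the same inequality. Their number is less than $p$, so their mean exists, lies in $K_0^h$, and satisfies it too. Since $K_0$ is dense in $K_0^h$, we get $\lambda(b)\le|\mu|^p$, a contradiction.

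Hence $P(z)$ has the same initial form as $P(\beta)$. Every element of $K_0[z]$ can be written $\sum P_i(z)s^i$ with $\deg P_i<p$. So the residue field of $\nu'$ is contained in $\kappa(t^p)$, where $\kappa$ is the residue field of $(K,\nu_\pi)$. In that field $t^p$ is not a $p$-th power.

\emph{A family of smooth hypersurfaces.} Take a regular model $B_{\mathfrak p}$ of $\nu'$ as in Lemma \ref{open}, with $s\in B$ and all $e_j/\mu^p\in\mathfrak p$. By the previous step, the restriction of $s$ to $C=\operatorname{Spec}B/\mathfrak p$ has nonzero differential. After localizing, this differential vanishes nowhere on $C$. For $\gamma,t_0\in k$ put
$$h=s-t_0^p-\sum_{j\ge1}(-\gamma)^je_j/\mu^p\in B .$$
On $C$ this function equals $s-t_0^p$. So the hypersurface $h=0$ is smooth at each of its points lying on $C$.

The equation $h=0$ has the solution
$$z_0=\beta+\mu(t_0+\epsilon)\in K_0^{1/p},\qquad \epsilon^p=\sum_{j\ge1}(-\gamma)^je_j/\mu^p .$$
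Now $\tau_{-\gamma}b=b+\sum_{j\ge1}(-\gamma)^j(g_j^p+e_j)$ differs from $z_0^p$ by a $p$-th power in $K_0$. So $\tau_\gamma$ extends to an isomorphism from $(K_0(z_0),\nu_\gamma)$ onto $(K,\nu)$. It remains to see that, for suitable $\gamma$ and $t_0$, the valuation $\nu_\gamma$ of $K_0(z_0)$ is centred on $C$.

\emph{Choice of $\gamma$ and $t_0$.} Let $P\in K_0[Z]$ be nonzero, and write $P(\beta+\mu t)=\sum p_it^i$. The value of $P(z)$ for $\nu'$ is $\max|p_i|_\pi$. By Lemma \ref{tube} b), for general $\gamma$ the valuations $\nu_\gamma$ and $\nu_\pi$ agree on the $p_i$ and the $e_j$. In particular $|\epsilon|_\gamma<1$. For such a $\gamma$ and general $t_0$, the value of $P(z_0)$ for $\nu_\gamma$ is then $\max|p_i|_\pi$.

Apply this to the numerators and denominators of finitely many elements of $B$: generators of $B$, generators of $\mathfrak p$, and elements whose quotients are $x_1,\dots,x_{d-1},y,z$. The substitution $z\mapsto z_0$ then maps $B$ into the valuation ring of $\nu_\gamma$. Its image has fraction field $K_0(z_0)$, and the centre is a closed point $\mathfrak n$ of $C$.

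The ring $B_{\mathfrak n}/(h)$ is regular of dimension $d$ and maps onto a model of dimension $d$, so it is equal to that model. Thus $(K,\nu)$ has a regular model, and Proposition \ref{equiv} applies.
\end{proof}

\subsection{Large local degree}
When the local degree is large, the functions which detect the translation have high degree in $c$. The fixed polynomial $b$ has low degree, and for this reason it is almost invariant.

\begin{lemma}\label{abyss}
Suppose that $q(\rho)>J$ for all $\rho$ in a non-empty open interval. Then there are $\pi\in L^*$ with $|\pi|>r$ and $\theta<1$ such that
$$|f_j|_\pi\le\theta|f|_\pi\qquad\text{for all }f\in K_0\text{ and }1\le j\le J .$$
\end{lemma}

\begin{proof}
Let $n(\rho)$ be the least degree of a nonzero polynomial of $L[Y]$ with a zero in $D_\rho$. This is a monotone function with integer values, so the interval contains $\rho_1<\rho_0$ with $n(\rho_1)=n(\rho_0)=n$. Let $Q$ have degree $n$ and a zero in $D_{\rho_1}$. Choose $\pi\in L^*$ with $\rho_1<|\pi|<\rho_0$, such that $|\pi|$ is not the distance from $y$ to a zero of $Q$.

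Let $m>J$ be the number of zeros of $Q$ in $D_{|\pi|}$. By \eqref{newton}, $Q_m$ is the only coefficient of largest absolute value in $\tau_cQ$.

A nonzero polynomial $a$ of degree less than $n$ has no zero in $D_{\rho_0}$. So $|a|_\pi=|a|$ and $|a_j|\le|a|(|\pi|/\rho_0)^j$. The polynomials $a_j$, and the $Q_j$ with $j\ge1$, also have degree less than $n$. Hence there is one $\theta<1$ for which the required inequalities hold for $Q$ and for all such $a$.

Expand a polynomial as $f=\sum a^{(i)}Q^i$ with $\deg a^{(i)}<n$. If $a^{(i)}\ne0$, the only dominant term of $\tau_c(a^{(i)}Q^i)$ has degree $mi$ in $c$. These degrees are distinct, so $|f|_\pi=\max_i|a^{(i)}Q^i|_\pi$. Leibniz's rule and Lemma \ref{tube} a) now give the inequalities for $f$. They extend to quotients by \eqref{inverse}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
We may assume that $\nu$ is not degenerate. Take $\pi$ and $\theta$ from Lemma \ref{abyss}, with $J=\deg_yb$. For $g\in K_0$, the element $(g^p)_j$ is $(g_{j/p})^p$ if $p$ divides $j$, and zero otherwise. So for $1\le j\le J$,
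$$\lambda(b_j)\le|(b-g^p)_j|_\pi\le\theta\,|b-g^p|_\pi .$$
Taking the infimum over $g$ gives $\lambda(b_j)\le\theta\lambda(b)<\lambda(b)$. For $j>J$ we have $b_j=0$. Proposition \ref{crit} applies.
\end{proof}

\begin{example}\label{ex}
Suppose that every disc $D_\rho$ with $\rho>r$ contains an element purely inseparable over $L$, and that $|L^*|$ has infinite index in $|L(y)^*|$. Then $q(\rho)\to\infty$ as $\rho\to r$, so all the coverings $z^p=b$ are uniformizable.

Indeed each disc is stable under the automorphisms of $\overline L$ over $L^h$. A polynomial with a zero $a\in D_\rho$ therefore has at least $[L^h(a):L^h]$ zeros there. Given finitely many nonzero $f\in L[Y]$, we have $|f(a)|=|f(y)|$ for all $a\in D_\rho$ once $\rho$ is close to $r$. So the ramification index of $L^h(a)$ tends to infinity.
\end{example}

\section{\textbf{The remaining case}}

\begin{corollary}\label{D}
Suppose that some rational valuation of rational rank one in dimension four is not uniformizable. Then there is such a valuation on a field $k(x_1,\dots,x_4)(b^{1/p})$, with $b$ a polynomial. It is not degenerate. Moreover, let $y$ be any of the four coordinates and $L$ the field generated by the other three. Then:

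\noindent a) for every $\pi\in L^*$ with $|\pi|>r$ there is $j\ge1$ with $\lambda(b_j)\ge\lambda(b)$;

\noindent b) the inequality $q(\rho)\le\deg_yb$ holds for a dense set of $\rho>r$.
\end{corollary}

\begin{proof}
Let $K$ carry the given valuation. By \cite[Theorem 1.3.2]{Te}, some finite purely inseparable extension $K'$ of $K$ has a regular model. For large $n$, the field $K'^{p^n}$ is contained in $K$ and has a regular model. Join it to $K$ by extensions of degree $p$. By Proposition \ref{equiv}, one of these steps is $F\subset F(b'^{1/p})$, where $F$ has a regular model $R$ and $F(b'^{1/p})$ is not uniformizable.

Multiplying by a $p$-th power, we may assume that $b'\in R$. Let $u$ be parameters of $R$, numbered so that $g=\partial b'/\partial u_1\ne0$, and put $\eta=\max|u_i|$. Let $b$ be the Taylor polynomial of $b'$ of degree $N$, where $\eta^N<|g|^2$. Hensel's lemma gives $\epsilon\in F^h$ with
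$$b(u_1+\epsilon,u_2,u_3,u_4)=b',\qquad|\epsilon|<|g| .$$
Put $x=(u_1+\epsilon,u_2,u_3,u_4)$. The field $F(\epsilon)$ is finite and separable over $k(b',u_2,u_3,u_4)$, hence over $k(x)$.

Let $\varphi$ be an embedding of $F(\epsilon)\cdot k(x)^h$ in $\overline F$ over $k(x)^h$. It fixes $b',u_2,u_3,u_4$, and $\delta=|\varphi u_1-u_1|=|\varphi\epsilon-\epsilon|<|g|$. The Taylor expansion of $b'$ gives
$$0=\varphi b'-b'=g\cdot(\varphi u_1-u_1)+w,\qquad|w|\le\delta^2 .$$
So $\delta=0$ and $\varphi$ is the identity. Thus $F^h=k(x)^h$.

The fields $F(b'^{1/p})$ and $k(x)(b(x)^{1/p})$ therefore have the same henselization. By Proposition \ref{equiv}, the second is not uniformizable. The other assertions follow from Theorem \ref{B}, Proposition \ref{crit} and Theorem \ref{C}.
\end{proof}

\begin{remark}
The simplest shape for which the criterion can fail is
$$z^p=y+x_1y^p+b_0(x_1,x_2,x_3).$$
This is a torsor under one of Russell's forms of the additive group \cite{Ru}. If $\pi$ is a $p$-th power, the only obstruction is $b_p=\pi^px_1$, and the criterion reads $|\pi|^p\lambda(x_1)<\lambda(b)$. When this fails for all $|\pi|>r$, the translation in $y$ is of no use and one must move in another direction.
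\end{remark}

\noindent\textbf{Problem.} Show that the conditions of Corollary \ref{D} cannot hold in all systems of coordinates at once. This would complete local uniformization for rational valuations of rational rank one in dimension four.

\end{document}
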